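\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{scholium}{Scholium}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\GG}{\mathbf G}
\newcommand{\EE}{\mathbf E}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bg}{\mathbf g}
\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
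\newcommand{\St}{\mathrm{St}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\def\lra{\longrightarrow}
\def\hb{{\rm H}_{\rm b}}
\def\lft{L^\infty}
\def\bsl{\backslash}
\begin{document}
\title[The exact range of vanishing]{The exact range of vanishing in bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the bounded cohomology of a lattice in a simple group of rank $r$ over a local field is infinite-dimensional in every degree $n\geq 2r$. This holds for real coefficients, and for all unitary or superreflexive coefficients in which the centre fixes a non-zero vector. Hence the known vanishing and invariance theorems hold precisely below twice the rank. In particular, free groups and surface groups have infinite-dimensional real bounded cohomology in all degrees $n\geq2$.
\end{abstract}
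\maketitle

\section{Introduction}

Throughout, $k$ is a local field, Archimedean or not, and $\GG$ is a connected, simply connected, almost $k$-simple $k$-group of $k$-rank $r\geq1$. We write $G=\GG(k)$, fix a lattice $\Gamma<G$ and denote by $\Gamma_0$ the finite group of elements of $\Gamma$ that are central in $G$. Unitary and superreflexive representations are continuous and act on separable spaces.

\bigskip

For $G=\SL_d(k)$, Monod~\cite{M07} proved two statements in degrees $n\leq r=d-1$. The first is \textbf{(i)}~\emph{vanishing}: $G$ and $\Gamma$ have no bounded cohomology with coefficients in unitary or superreflexive representations without invariant vectors. The second is \textbf{(ii)}~\emph{invariance}: the real bounded cohomology of $\Gamma$ is restricted from $G$. He later extended both to every $G$ as above and to all $n<2r$ \cite[1.1, 1.4, 1.6]{M10}. In degree two they go back to Burger--Monod~\cite{BM}.

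To our knowledge, it has remained open whether (i) or (ii) ever fails when $r\geq2$. In rank one they fail for free and surface groups in degree two \cite{Brooks},\cite{BG} and in degree three, where Soma~\cite{Soma} found non-zero classes of seminorm zero. Whether these groups have any real bounded cohomology above degree three is a long-standing problem, see~\cite{Heuer},\cite{BF}.

\medskip

We determine all the degrees in which (i) and (ii) hold. In the three theorems below, the assertions for $n<2r$ are those of~\cite{M10}; our contribution is the range $n\geq2r$.

\begin{theorem}\label{thm:G}
Let $V$ be $L^2(G)$ or $L^2_0(\Gamma\bsl G)$. Then $\hb^n(G,V)$ vanishes for $n<2r$ and is infinite-dimensional for every $n\geq 2r$.
\end{theorem}

For the lattice, the answer does not depend on the representation. One must only exclude $W^{\Gamma_0}=0$, in which case all cohomology vanishes because $\Gamma_0$ is finite and normal.

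\begin{theorem}\label{thm:lat}
Let $W$ be a unitary representation of $\Gamma$, or a uniformly bounded representation on a superreflexive space. Assume $W^\Gamma=0$ and $W^{\Gamma_0}\neq0$. Then $\hb^n(\Gamma,W)$ is
\begin{itemize}
\item zero for $n<2r$;
\item an infinite-dimensional Banach space for $n=2r$;
\item non-Hausdorff, and hence infinite-dimensional, for every $n>2r$.
\end{itemize}
\end{theorem}

The same threshold governs trivial coefficients:

\begin{theorem}\label{thm:res}
The restriction $\hb^n(G,\RR)\lra\hb^n(\Gamma,\RR)$ is an isomorphism if and only if $n<2r$. Its cokernel is infinite-dimensional for every $n\geq2r$, and $\hb^n(\Gamma,\RR)$ is non-Hausdorff for every $n>2r$.
\end{theorem}

For instance, $\hb^n(\SL_d(\ZZ),\RR)$ is infinite-dimensional for all $n\geq2d-2$. Taking $G=\SL_2(\RR)$, we find that non-abelian free groups of finite rank and closed orientable hyperbolic surface groups have infinite-dimensional $\hb^n(-,\RR)$ for all $n\geq2$. If $k$ is non-Archimedean, then $\hb^n(G,\RR)=0$ for $n>0$ by~\cite{M24}, so the positive degrees in which $\hb^n(\Gamma,\RR)$ vanishes are exactly those below $2r$.

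All three results follow from Theorem~\ref{thm:main}. The mechanism behind the degrees $n>2r$ can be seen in a short independent argument for free groups, Example~\ref{ex:free}, which we suggest reading first.

\begin{scholium}
Above degree $2r$ our proof produces classes of seminorm zero; it says nothing about reduced bounded cohomology there. Nor does it compute $\hb^n(G,V)$ for a given irreducible $V$. For automorphism groups of regular trees, this has been done by Zhao~\cite{Zhao}.
\end{scholium}

\section{General setting}

Let $W$ be either as in Theorem~\ref{thm:lat} or the trivial module $\RR$. We regard $W$ as a real space and replace its norm by an equivalent invariant one. Choose $\Gamma_0$-fixed unit vectors $v\in W$ and $v^*\in W^*$ with $\langle v,v^*\rangle=1$. Give $\Gamma\bsl G$ total mass one and consider the spaces of $\Gamma$-equivariant maps
$$V=\lft(G,W)^\Gamma\ \subseteq\ U=L^{2}(G,W)^\Gamma ,$$
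where the $L^2$-norm is taken over $\Gamma\bsl G$ and $G$ acts by right translations. Both are coefficient modules in the sense of~\cite{M01}, and $U$ is superreflexive (see~\cite[\S2]{M07}). If $W=\RR$, let $V_0\subseteq U_0$ be the subspaces of functions of integral zero. Otherwise put $V_0=V$ and $U_0=U$. Thus $U=U^G\oplus U_0$ and $V=U^G\oplus V_0$.

\begin{theorem}\label{thm:main}
Let $E$ be $V_0$ or $U_0$.

\noindent
(i) $\hb^n(G,E)=0$ for $n<2r$, and $\hb^{2r}(G,E)$ is Hausdorff.

\noindent
(ii) $\hb^{2r}(G,E)$ is infinite-dimensional.

\noindent
(iii) $\hb^n(G,E)$ is not Hausdorff for any $n>2r$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:G}, \ref{thm:lat} and~\ref{thm:res}]
An operator between Banach spaces whose range has finite codimension has closed range. Hence a non-Hausdorff bounded cohomology space is infinite-dimensional. Theorem~\ref{thm:G} is the case $E=U_0$ with $W=\ell^2(\Gamma)$ or $W=\RR$. Induction \cite[10.1.3]{M01} identifies $\hb^n(\Gamma,W)$ with $\hb^n(G,V)$, which gives Theorem~\ref{thm:lat}. For $W=\RR$ it turns the restriction into the inclusion of the first summand of $\hb^n(G,\RR)\oplus\hb^n(G,V_0)$, which gives Theorem~\ref{thm:res}.
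\end{proof}

We use the structure theory of~\cite[\S21]{Borel} and~\cite[Chap.~I]{Margulis}. Let $A<G$ be a maximal split torus and $Z$ its centraliser, so that $Z/A$ is compact. Let $\cW$ be the Weyl group, with simple reflections $\Pi$, length $\ell$ and longest element $w_0$. Let $P=ZN$ and $ZN^-$ be opposite minimal parabolics, and $P_I\supseteq P$ ($I\subseteq\Pi$) the standard parabolics. The points of $B=G/P$ are called \emph{chambers}. Put
$$\xi_0=P,\qquad \eta_0=w_0P,\qquad y_0=(\xi_0,\eta_0),\qquad Y=Gy_0\cong G/Z.$$
The set $Y$ consists of the couples of opposite chambers. It is open and conull in $B^2$, has an invariant measure, and carries the right $\cW$-action $(gy_0)w=gwy_0$. Fix a compact neighbourhood $Y_0$ of $y_0$ in $Y$. Compact analytic manifolds such as $G/P_I$ and $B^2$ are given metrics that are locally bi-Lipschitz to a norm in charts. The norm $\|\cdot\|_\Lip$ is the sum of the sup-norm and the Lipschitz constant.

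Let $X$ be the symmetric space or the Bruhat--Tits building of $G$. The group $Z$ acts cocompactly by translations on a flat $\fa\subseteq X$. We choose an origin $o\in\fa$ and view roots as linear forms on $\fa$, with $\beta(a'o)=\log|\beta(a')|$ for $a'\in A$. Fix $a\in A$ such that $a^tua^{-t}\to1$ as $t\to+\infty$ for all $u\in N^-$, and scale the metric so that $\dist(o,ao)=1$.

The letters $C,\kappa$ denote positive constants, not always the same, which depend only on $G$, $\Gamma$, $W$, the degree and such fixed choices.

\begin{lemma}\label{lem:basic}
(a) Given $y\in Y$ and a ball of radius $t\geq1$ in $X$, at most $Ct^r$ elements $\gamma\in\Gamma$ satisfy both $\gamma^{-1}y\in Y_0\cW$ and $\gamma o\in$ that ball.

\noindent
(b) If $\gamma\in G$ is not central and $y,y'\in Y$, then $\{x\in G:\gamma xy=xy'\}$ is null.
\end{lemma}

\begin{proof}
(a) If $y=gy_0$, the points $\gamma o$ lie within bounded distance of the flat $g\fa$; and $\Gamma$ is discrete.

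(b) The set is Zariski closed, so it is null unless it is all of $G$. In that case, all elements $\gamma_1^{-1}\gamma_2$, with $\gamma_1,\gamma_2$ conjugate to $\gamma$, fix $y$. They generate a normal subgroup that is not Zariski dense, hence finite. So $\gamma$ has a finite conjugacy class and is central.
\end{proof}

The combinatorial input is the following. An \emph{$m$-box} is a set of integer points
$$Q=(q_0,q_1]\times(q_1,q_2]\times\cdots\times(q_{m-1},q_m],\qquad 0\leq q_0<\cdots<q_m .$$
We always write $q_0,\ldots,q_m$ for the endpoints of the box under discussion.

\begin{lemma}\label{lem:box}
For all $m,K\geq1$ there are an integer $L$, a family $\cQ$ of pairwise disjoint $m$-boxes in $\{1,\ldots,L\}^m$ and a random point $\lambda=(\lambda_1,\ldots,\lambda_m)$ of their union with the following property. For each $l$, conditionally on $(\lambda_i)_{i\neq l}$, every box contains $\lambda$ with probability at most $1/K$.
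\end{lemma}

\begin{proof}
For $m=1$, take $L=K$, the singletons and the uniform distribution.

Suppose $(L,\cQ,\lambda)$ is given for $m$. Take the rooted $K$-ary tree of height $L$, with leaves at level $0$. Number its vertices $1,2,\ldots$ in post-order, so that the subtree $T_u$ below and including a vertex $u$ is an interval ending at $u$. Write $u^j$ for the ancestor of $u$ at level $j$. For $Q\in\cQ$ and $u$ of level $q_0$, form the $(m+1)$-box
$$T_u\times(u^{q_0},u^{q_1}]\times\cdots\times(u^{q_{m-1}},u^{q_m}].$$
If $(x_0,\ldots,x_m)$ lies in it, then the lowest common ancestor of $x_0$ and $x_l$ has its level in $(q_{l-1},q_l]$. These levels determine $Q$, and then $u=x_0^{q_0}$. So the new boxes are disjoint.

The new random point is $(x,x^{\lambda_1},\ldots,x^{\lambda_m})$, where $x$ is a uniform leaf independent of $\lambda$. If $x^{\lambda_l}$ is omitted, we are conditioning on $x$ and $(\lambda_i)_{i\neq l}$, so each $Q$ has probability at most $1/K$. If $x$ is omitted, we are conditioning on $\lambda$ and $x^{\lambda_1}$. Then $u=x^{q_0}$ is uniform among $K^{\lambda_1-q_0}\geq K$ vertices.
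\end{proof}

For $i_0,\ldots,i_j\in\{0,\ldots,j\}$, let $\sgn(i_0,\ldots,i_j)$ be the signature if this is a permutation, and $0$ otherwise. This is a cocycle for the homogeneous differential $d$, because $d\sgn$ is alternating in $j+2$ variables that take only $j+1$ values.

\begin{example}\label{ex:free}
Let $F$ be free of countably infinite rank and $m\geq1$. We show that $\hb^{m+1}(F,\RR)\neq0$.

Given $K$, apply Lemma~\ref{lem:box} and name some of the free generators $(i,\epsilon)$, where $0\leq i\leq L$ and $\epsilon\in\{\pm1\}^\cQ$. An \emph{occurrence} of $Q\in\cQ$ is a path in the Cayley tree reading
$$(q_0,\epsilon^{q_0})\,(q_0+1,\epsilon^{q_0+1})\cdots(q_m,\epsilon^{q_m})$$
for some $\epsilon^i$. Its sign is $\epsilon_Q=\epsilon^{q_0}(Q)\,\epsilon^{q_m}(Q)$. Deleting its edges of indices $q_0,q_1,\ldots,q_m$ leaves $m+2$ components, which we number in order. Pull back the cocycle $\sgn$ to $F$ by this numbering and multiply it by the sign. The sum over all occurrences of all boxes is an invariant $(m+1)$-cocycle $c$.

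Suppose that an occurrence puts $g_0,\ldots,g_{m+1}$ into the components $0,\ldots,m+1$ in this order. Then it lies on the geodesic from $g_0$ to $g_{m+1}$. The indices of the edges that follow the projections of $g_1,\ldots,g_m$ to this geodesic form a point of $Q$. This determines $Q$, and then the occurrence. Hence $\|c\|\leq(m+2)!$.

Now let $c=db$ with $b$ invariant and bounded. Choose the $\epsilon^i$ uniformly and independently, and put $x_0=1$, $x_{i+1}=x_i\cdot(i,\epsilon^i)$. If $Q$ is the box of $\lambda$, then
$$1=\epsilon_Q\,c(x_0,x_{\lambda_1},\ldots,x_{\lambda_m},x_{L+1}).$$
Expand $c=db$ and take expectations. By invariance, the value of $b$ on the face omitting $x_0$ does not depend on $\epsilon^{q_0}$, so this face contributes nothing. The same holds for $x_{L+1}$ and $\epsilon^{q_m}$. For the face omitting $x_{\lambda_l}$, average first over $\lambda_l$. This replaces $\epsilon_Q$ by a convex combination of orthonormal functions with weights at most $1/K$. By Cauchy--Schwarz, $1\leq m\|b\|K^{-1/2}$. As $K$ is arbitrary, the open mapping theorem shows that $\hb^{m+1}(F,\RR)\neq0$.
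\end{example}

\begin{note}
Testing cochains on tuples along a geodesic follows Bucher--Monod~\cite{BuM}. The recursion in Lemma~\ref{lem:box} was suggested by the inverse Ackermann phenomenon for range queries~\cite{Yao}. In the general case, Proposition~\ref{prop:corners} will take over the role of the two end edges of an occurrence, and the invariant measure on $\Gamma\bsl G$ that of the random word.
\end{note}

\section{Proof of Theorem~\ref{thm:main}(i)}

This section recasts the method of~\cite{M10}, namely a measurable Solomon--Tits theorem applied to two copies of the Tits building. We give the argument because we need its outcome above degree $2r$ as well.

A \emph{cycle} is a finite signed measure on $B$ whose image under $\pi_s\colon B\to G/P_{\{s\}}$ is zero for each $s\in\Pi$. Let $\St\subseteq L^1(B)$ be the space of absolutely continuous cycles. If $(\xi,\zeta)=gy_0$, the \emph{apartment}
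$$[\xi,\zeta]=\sum_{w\in\cW}(-1)^{\ell(w)}\delta_{gw\xi_0}$$
is a cycle, and $\xi$ is its only chamber opposite to $\zeta$. For $(\xi,\zeta)\notin Y$ we put $[\xi,\zeta]=0$. Let $\cL_j=\bigoplus_{|I|=j}L^1(G/P_I)$, with $\partial\colon\cL_j\to\cL_{j+1}$ the alternating sum of push-forwards.

\begin{lemma}\label{lem:ST}
(a) Every cycle $\sigma$ satisfies $\sigma=\int[\xi,\zeta]\,d\sigma(\xi)$ for every $\zeta\in B$.

\noindent
(b) The complex $0\to\St\to\cL_0\to\cdots\to\cL_r=\RR\to0$ has a bounded linear contracting homotopy.
\end{lemma}

\begin{proof}
Form the analogue of $\cL_\bullet$ with all finite signed measures. Let $\cL'_\bullet$ be the subcomplex obtained by requiring, in degree zero only, that the measure vanish on the cell $Pw_0\xi_0$. Put $\Pi_w=\{s\in\Pi:\ell(ws)>\ell(w)\}$. The space $G/P_I$ is partitioned by the images of the cells $Pw\xi_0$ with $I\subseteq\Pi_w$, and these cells map injectively. Any other cell maps into the image of a shorter one.

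Filter $\cL'_\bullet$ by length. The graded piece of $w\neq w_0$ is the space of measures on $Pw\xi_0$ tensored with the complex of all subsets of $\Pi_w\neq\varnothing$, and so it is contractible. The contractions of the pieces give a map $\fh_0$ such that $\mathfrak n=1-\partial\fh_0-\fh_0\partial$ lowers the filtration. Hence $\fh=\fh_0(1+\mathfrak n+\mathfrak n^2+\cdots)$ contracts $\cL'_\bullet$. It is a finite signed sum of push-forwards by partially defined Borel maps.

In particular, a cycle vanishing on the chambers opposite to $\xi_0$ is zero. Applied to the difference of the two sides, this gives (a) for $\zeta=\xi_0$, hence for all $\zeta$.

For (b), average the conjugates of $\fh$ over a compact subgroup that is transitive on $B$. The average is dominated by a positive bounded kernel commuting with this subgroup. Such a kernel sends invariant measures to invariant measures, so the average preserves absolute continuity. It is a contracting homotopy of $\cL_\bullet$ in positive degrees, and $1-\fh\partial$, for the averaged $\fh$, projects $\cL_0$ onto $\St$.
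\end{proof}

For a coefficient module $E$, let $\cN(E)\subseteq\lft(B^2,E)$ be the annihilator of $\St\otimes\St$, and put $\cM(E)=\lft(B^2,E)/\cN(E)$. Since $\hb^0$ is always Hausdorff, part~(i) of the theorem is contained in the next statement.

\begin{proposition}\label{prop:shift}
Let $E$ be $V_0$ or $U_0$. Then $\hb^n(G,E)=0$ for $n<2r$. For every $m\geq0$ there is a topological isomorphism $\hb^{2r+m}(G,E)\cong\hb^m(G,\cM(E))$.
\end{proposition}

\begin{proof}
Take the projective tensor product of two copies of $\cL_\bullet$ with the predual of $E$, and dualise. By Lemma~\ref{lem:ST}(b) we obtain an exact sequence of coefficient modules and adjoint maps
$$0\lra E\lra E_1\lra\cdots\lra E_{2r}=\lft(B^2,E)\lra\cM(E)\lra0 .$$
Each $E_j$ is a sum of modules $\lft(G/P_I\times G/P_J,E)$ with $(I,J)\neq(\Pi,\Pi)$.

These modules have no bounded cohomology in any degree. Indeed, suppose $I\neq\Pi$, and let $R\triangleleft P_I$ be the product of the split centre $A_I\subseteq A$ of the Levi factor with the unipotent radical. By induction and by amenability of $R$ \cite[10.1.3, 8.5.3]{M01}, the cohomology in question is that of $P_I$ with coefficients in $\lft(G/P_J,E)^R$. The $P_I$-orbit of $w_0P_J$ is conull, and the stabiliser in $R$ of each of its points contains a conjugate of $A_I$. By Moore's theorem in the form given in~\cite[\S2]{M07}, an unbounded subgroup of $G$ fixes no non-zero vector of $U_0\supseteq E$. Hence $\lft(G/P_J,E)^R=0$.

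The functors $\lft(G^{j+1},-)^G$ are exact on adjoint short exact sequences \cite[8.2.5]{M01}. Splitting our sequence into short ones, we obtain $2r$ connecting isomorphisms. They and their inverses are continuous by the open mapping theorem.
\end{proof}

It remains to study $\hb^m(G,\cM(E))$. By the exactness just quoted, each $j$-cochain lifts to $\lft(G^{j+1}\times B^2,E)^G$. We now explain how such cochains will be built and evaluated.

A \emph{pair} is a product $z=\sigma\otimes\sigma'$ of two non-zero apartments. It is a measure on $B^2$ of total mass zero with $|\cW|^2$ atoms of weight $\pm1$. We write $\varphi(z)=\int\varphi\,dz$, and call $z$ \emph{generic} if its atoms lie in $Y$. Let $\cE$ be the linear span of the pairs. For $g\in G$, Lemma~\ref{lem:ST}(a) shows that the non-zero elements $[\xi,gP]\otimes[\eta,gP]$ form a basis of $\cE$. Those occurring in the expansion of a pair $z$ are the \emph{$g$-children} of $z$. There are at most $|\cW|^2$ of them, and their coefficients are $\pm1$.

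Let $c(\bg;z)\in W$ be Borel and $\Gamma$-equivariant in $(\bg,z)\in G^{j+1}\times\cE$, linear in $z$, and uniformly bounded when $z$ ranges over the pairs. Define $\tilde c\in\lft(G^{j+1}\times B^2,V)^G$ by
$$\tilde c(\bg;\xi,\eta)(x)=c\big(x\bg;\,x([\xi,g_0P]\otimes[\eta,g_0P])\big).$$
It has the same bound as $c$, and $\tilde c(\bg;z)(x)=c(x\bg;xz)$ for $z\in\cE$. By Lemma~\ref{lem:ST}(a), a bounded Borel function that annihilates $\cE$ also annihilates $\St\otimes\St$. Thus $c\mapsto\tilde c$ commutes with $d$ modulo $\cN(V)$.

Any $\varphi\in\lft(G^{j+1}\times B^2,U)^G$ has the form $\varphi(\bg;hy_0)=h\varphi^\flat(h^{-1}\bg)$ with $\varphi^\flat\in\lft(G^{j+1},U)^Z$, because $Y$ is conull. Fix a compact neighbourhood $\Omega$ of $1$ in $G$. Let $\varphi[\bg;y]\in U$ be the average of $\varphi(g_0k_0,\ldots,g_jk_j;y)$ over $\bk\in\Omega^{j+1}$. This is defined and continuous on all of $G^{j+1}\times Y$, and the averaging commutes with $d$. Moreover:
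\begin{itemize}
\item[(E1)] $\|\varphi[\bg;hy_0]-h\varphi[\bg;y_0]\|\leq\varepsilon\|\varphi\|$ whenever all $g_l^{-1}hg_l$ lie in a neighbourhood of $1$ that depends only on $\varepsilon$ and $j$.
\item[(E2)] If $\varphi$ ranges in $\cN(U)$, then $\varphi[\bg;z]=0$ for every generic pair $z$.
\end{itemize}
The first property follows from $\varphi[\bg;hy_0]=h\varphi[h^{-1}\bg;y_0]$ and the continuity of translations in $L^1(G)$. For the second, convolve both apartments of $z$ with an approximate identity on $G$ and use continuity on $Y$.

Finally, fix an apartment $\sigma_+$ supported in $N^-\xi_0$ with weight $1$ at $\xi_0$. Fix also an apartment $\sigma_-$ supported in $N\eta_0$ with weight $1$ at $\eta_0$. To obtain them, move an apartment into the open cell and translate it by $N^-$ or $N$. Put
$$z(T)=a^T\sigma_+\otimes a^{-T}\sigma_- .$$
This pair has weight $1$ at $y_0$ and no other atom in $y_0\cW$. Its atoms tend to $y_0$ as $T\to+\infty$, so it is generic for large $T$.

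\section{Proof of Theorem~\ref{thm:main}(ii)}

Let $S\subseteq A$ be the identity component of the common kernel of a set of roots that does not span $\fa^*$. There are finitely many such tori, and they are non-trivial. Let $H$ be the centraliser of $S$ and $\cW_H$ its Weyl group, and put
$$D=\{u\in\cW:\ uPu^{-1}\cap H=P\cap H\}.$$
Then $1\in D$, and $D$ is a set of representatives for $\cW_H\bsl\cW$. If $\fa^+$ is the positive Weyl chamber, the chambers $u\fa^+$ ($u\in D$) tile the positive chamber of $H$. The latter is a convex cone containing a line.

Call a Lipschitz function $\alpha$ on $B^2$ \emph{balanced} if it vanishes outside $Y$ and satisfies $\sum_{u\in D}\alpha(yu)=0$ for all $y\in Y$ and all such $D$. This notion is $G$-invariant.

To produce balanced functions, let $\varpi_1,\ldots,\varpi_r$ span the edges of $\fa^+$. For $\chi\in\fa^*$ that vanishes on no $w\varpi_i$, put $\nu(w)=\prod_i\chi(\varpi_i)/\chi(w\varpi_i)$. Then $\nu(1)=1$, and
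$$\sum_{u\in D}\nu(wu)=0\qquad(w\in\cW).$$
Indeed, off finitely many hyperplanes, the Fourier transform of the indicator of $w\fa^+$ is $\prod_i\chi(w\varpi_i)^{-1}$ times a non-zero constant independent of $w$. On the other hand, the Fourier transform of the indicator of a cone containing a line is supported in a hyperplane. So the rational function $\sum_u\nu(wu)$ of $\chi$ vanishes identically. Consequently, for every Lipschitz function $f$ supported in $Y_0$, the function
$$\alpha_f(y)=\sum_{w\in\cW}\nu(w)f(yw^{-1})$$
is balanced, and $\|\alpha_f\|_\Lip\leq C\|f\|_\Lip$.

\begin{note}
The weights $\nu$ come from the valuation on cones of Lawrence and Khovanskii--Pukhlikov, see~\cite{Barvinok}. In rank one, balanced means antisymmetric, and our cocycles are of the kind used in~\cite{Brooks},\cite{BG}. For $\SL_d$, the condition was suggested by the indecomposables in the tensor square of the Steinberg module~\cite{CRR}.
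\end{note}

\begin{lemma}\label{lem:cancel}
Let $\alpha$ be balanced and $H$ as above. If all chambers of the apartments $\sigma,\sigma'$ are within distance $\delta$ of $H\cW\xi_0$, then $|\alpha(\sigma\otimes\sigma')|\leq C\delta\|\alpha\|_\Lip$.
\end{lemma}

\begin{proof}
Put $B_H=H/(P\cap H)$. For $u\in D$, define $j_u\colon B_H\to B$ by $h\mapsto hu\xi_0$. The images of these maps cover $H\cW\xi_0$. Any two points $\xi,\xi'\in B_H$ are represented by $h$ and $hw'$ for some $h\in H$ and $w'\in\cW_H$. The relative position of $j_u\xi$ and $j_{u'}\xi'$ is then $u^{-1}w'u'$.

Move each atom of $\sigma$ to a nearest point $j_u\xi$. This yields measures $\sigma_u$ on $B_H$, of total variation at most $|\cW|$, such that
\begin{equation}\label{eq:approx}
\sigma(\phi)=\sum_{u\in D}\sigma_u(\phi\circ j_u)+O(\delta\|\phi\|_\Lip)
\end{equation}
for all Lipschitz functions $\phi$ on $B$.

Suppose that $s\in\Pi$ and $u,us\in D$. Then $\pi_sj_u=\pi_sj_{us}$. By the formula for relative positions, this map is injective and its image misses that of $\pi_sj_{u'}$ for $u'\neq u,us$. It is an immersion, because the root of the reflection $usu^{-1}$ is not a root of $H$. So it is bi-Lipschitz. Therefore any Lipschitz function $\phi$ on $B_H$ can be transported to its image, extended by zero to the other images, and then extended to $G/P_{\{s\}}$, with norm at most $C\|\phi\|_\Lip$. The cycle $\sigma$ annihilates the pull-back of this extension to $B$. Thus \eqref{eq:approx} gives $\sigma_u(\phi)+\sigma_{us}(\phi)=O(\delta\|\phi\|_\Lip)$. Since $D$ is connected by galleries,
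$$\sigma_u(\phi)=(-1)^{\ell(u)}\sigma_1(\phi)+O(\delta\|\phi\|_\Lip).$$
The same holds for $\sigma'$. Up to $O(\delta\|\alpha\|_\Lip)$, the number $\alpha(\sigma\otimes\sigma')$ is therefore the integral against $\sigma_1\otimes\sigma'_1$ of
$$\sum_{u,u'\in D}(-1)^{\ell(u)+\ell(u')}\alpha(j_u\xi,j_{u'}\xi').$$
A term can be non-zero only if $w'u'=uw_0$. This forces $w'$ to be the longest element of $\cW_H$, and then determines $u'$ from $u$. In that case the sign does not depend on $u$, and $(j_u\xi,j_{u'}\xi')=(hy_0)u$. The sum vanishes because $\alpha$ is balanced.
\end{proof}

\begin{proposition}\label{prop:corners}
One can assign to each pair $z$, in a Borel and $G$-equivariant way, a set $\cV(z)\subseteq X$ of at most $C$ points, called its \emph{corners}, such that for all $f$ and all $t\geq0$
\begin{equation}\label{eq:tail}
\sum_{\gamma\in\Gamma\,:\ \dist(\gamma o,\cV(z))\geq t}|\alpha_f(\gamma^{-1}z)|\ \leq\ C\|f\|_\Lip\,e^{-\kappa t}.
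\end{equation}
\end{proposition}

\begin{proof}
For a non-divisible root $\beta$, the root group $N_\beta$ is $A$-equivariantly isomorphic, as a variety, to $\mathfrak g_\beta\oplus\mathfrak g_{2\beta}$. In these coordinates put $|u|_0=\max(\|u_\beta\|,\|u_{2\beta}\|^{1/2})$, and let
$$|u|=\sup_{h\in Z}e^{-\beta(ho)}|huh^{-1}|_0 .$$
As $Z/A$ is compact, we have $|u|_0\leq|u|\leq C|u|_0$. Moreover $|huh^{-1}|=e^{\beta(ho)}|u|$ for $h\in Z$.

The space $B$ is covered by the charts $wN^-\xi_0$, $w\in\cW$. A chamber in such a chart is uniquely of the form $\xi=\big(\prod_\beta u_{w,\beta}(\xi)\big)w\xi_0$ with $u_{w,\beta}(\xi)\in N_\beta$. Here $\beta$ runs, in a fixed order, over the non-divisible roots of $wN^-w^{-1}$. The \emph{walls} of $z=\sigma\otimes\sigma'$ are the affine hyperplanes
$$\{\beta=\log|u_{w,\beta}(\xi)|\}\subseteq\fa ,$$
for all chambers $\xi$ of $\sigma$ or $\sigma'$ and all $w,\beta$ such that $u_{w,\beta}(\xi)$ is defined and $\neq1$. Let $\cV_0(z)$ be the set of points that lie on $r$ walls with linearly independent roots. It has bounded cardinality, and $\cV_0(hz)=h\cV_0(z)$ for $h\in Z$. Define $\cV(z)$ as the union of the sets $g\cV_0(g^{-1}z)$, where $gy_0$ runs over the atoms of $z$ in $Y$.

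We claim that if $\alpha$ is balanced and $\dist(o,\cV_0(z))\geq t$, then
$$|\alpha(z)|\leq C\|\alpha\|_\Lip\, e^{-\kappa t}.$$
We may assume that $t$ is large. If $\kappa$ is small enough, $r$ independent walls with $\big|\log|u_{w,\beta}(\xi)|\big|<\kappa t$ would meet at distance less than $t$ from $o$. So the roots of all such walls fail to span $\fa^*$; let $S$ and $H$ be associated with them. Now $B$ is covered by fixed compact subsets of the charts. Each chamber $\xi$ of $\sigma$ or $\sigma'$ thus has a chart in which all $|u_{w,\beta}(\xi)|\leq C$. In that chart, $|u_{w,\beta}(\xi)|\leq e^{-\kappa t}$ whenever $\beta$ is non-trivial on $S$. Deleting these coordinates moves $\xi$ by at most $Ce^{-\kappa t}$ and brings it into $H\cW\xi_0$. Lemma~\ref{lem:cancel} now proves the claim.

If $\alpha_f(\gamma^{-1}z)\neq0$, then some atom $y$ of $z$ satisfies $\gamma^{-1}y\in Y_0\cW$. Thus $\gamma^{-1}y=gy_0$ with $g$ in a fixed compact set. The claim, applied to $\alpha_f\circ g$ and $g^{-1}\gamma^{-1}z$, gives
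$$|\alpha_f(\gamma^{-1}z)|\leq C\|f\|_\Lip\,e^{-\kappa\dist(\gamma o,\cV(z))}.$$
Summing with the help of Lemma~\ref{lem:basic}(a), and decreasing $\kappa$, we obtain~\eqref{eq:tail}.
\end{proof}

In particular, the Poincar\'e series
$$c_f(z)=\sum_{\gamma\in\Gamma}\alpha_f(\gamma^{-1}z)\,\gamma v$$
is bounded on pairs. Viewed as a $0$-cochain that does not depend on $g_0$, it is a cocycle. To see that these series do not cancel out, we need to know that typical flats return slowly.

\begin{lemma}\label{lem:return}
Let $y,y'\in Y$ and $C_1>0$, and let $\Omega'\subseteq G$ be compact with $\Omega'y'$ in the interior of $Y_0$. Consider the set of those $x\in\Omega'$ for which some $\gamma\in\Gamma\setminus\Gamma_0$ satisfies
$$\dist(o,\gamma o)\leq C_1|\log\delta|\qquad\text{and}\qquad\dist(\gamma^{-1}xy,xy')\leq\delta .$$
Its measure tends to zero with $\delta$.
\end{lemma}

\begin{proof}
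Here constants may depend on the data of the lemma. Write $y=hy_0$ and let $\Lambda\cong\ZZ^r$ be a cocompact discrete subgroup of $A$. For small $\delta$ we have $\gamma^{-1}xhy_0\in Y_0$. Hence $\gamma^{-1}xha'$ lies in a fixed compact set $\Omega''$ for one of $O(|\log\delta|^r)$ elements $a'\in\Lambda$. Let $\Omega_{a'}$ be the set of $x\in\Omega'$ for which some $\gamma\in\Gamma\setminus\Gamma_0$ satisfies $\gamma^{-1}xha'\in\Omega''$ and $\dist(\gamma^{-1}xy,xy')\leq\delta$.

For fixed $a'$, only finitely many $\gamma$ occur, so the measure of $\Omega_{a'}$ tends to zero by Lemma~\ref{lem:basic}(b). It thus suffices to show that this measure is $O(\delta)$, uniformly for $a'$ outside a finite set.

For such $a'$ there is a one-parameter subgroup $u(t)$ of a root group, taken from a fixed finite list, with $a'u(t)a'^{-1}=u(\mu t)$ and $|\mu|$ as small as we wish. Let $x\in G$ and let $t$ range over a small fixed ball of $k$. Put $x_t=xhu(\mu t)h^{-1}$, so that $x_tha'=xha'u(t)$. If $x_t\in\Omega_{a'}$ with witness $\gamma$, then $\gamma^{-1}xha'$ lies in a fixed compact set. This leaves a bounded number of possibilities for $\gamma$. Note that $\gamma^{-1}x_ty=\gamma^{-1}xha'u(t)y_0$ and that $t\mapsto u(t)y_0$ is an immersion. Hence two parameters $t,t'$ with the same witness satisfy
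$$|t-t'|/C\ \leq\ \dist(\gamma^{-1}x_ty,\gamma^{-1}x_{t'}y)\ \leq\ 2\delta+C|\mu|\,|t-t'| .$$
It follows that $\{t:x_t\in\Omega_{a'}\}$ has measure $O(\delta)$. This set is empty for $x$ outside a fixed compact set. Integrating over $x$ and using the right invariance of Haar measure gives the required bound.
\end{proof}

We can now prove~(ii). Fix a generic pair $z=z(T)$ and an integer $J$. Choose $h_1,\ldots,h_J$ close to $1$ such that $h_iz$ has no atom in $h_jy_0\cW$ when $i\neq j$. Let $\Omega'$ be a small compact neighbourhood of $1$. For $x\in\Omega'$ and small $\delta$, put
$$f_j=\max\big(0,\,1-\dist(\cdot\,,xh_jy_0)/\delta\big).$$
Consider the series $c_{f_j}(xh_iz)$. The central $\gamma$ contribute $|\Gamma_0|v$ if $i=j$, and $0$ otherwise. For a suitable $C_1$, the $\gamma$ with $\dist(o,\gamma o)>C_1|\log\delta|$ contribute $O(\delta)$ by~\eqref{eq:tail}. By Lemma~\ref{lem:return}, we can choose $x$ so that the remaining $\gamma$ contribute nothing, for all $i$ and $j$.

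The $J$ functions $g\mapsto\langle c_{f_j}(gz),v^*\rangle$ are therefore linearly independent. They are continuous, by~\eqref{eq:tail} and the equivariance of the corners. On the other hand, if the $E$-component of $\tilde c_f$ is trivial in $\hb^0(G,\cM(E))$, then (E2) shows that $g\mapsto c_f(gz)$ lies in $U^G$, and so is constant. Hence $\hb^0(G,\cM(E))$ has dimension at least $J-1$. As $J$ is arbitrary, Proposition~\ref{prop:shift} gives~(ii).

\section{Proof of Theorem~\ref{thm:main}(iii)}

Fix $m\geq1$. We shall construct uniformly bounded $m$-coboundaries whose primitives cannot be uniformly bounded. Let $K\geq1$ and take $L,\cQ,\lambda$ from Lemma~\ref{lem:box}. \emph{The constants $C,\kappa$ never depend on $K$ or on the parameters chosen below.}

Call $O\subseteq Y_0$ \emph{$\rho$-sparse} if $\gamma O\cap O=\varnothing$ for all $\gamma\in\Gamma\setminus\Gamma_0$ with $\dist(o,\gamma o)\leq4\rho$. In that case, given $y\in Y$ and a ball of radius $2\rho$ in $X$,
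\begin{equation}\label{eq:sparse}
\text{the $\gamma$ with $\gamma o$ in the ball and $\gamma^{-1}y\in O$ form at most one coset of $\Gamma_0$.}
\end{equation}

\begin{lemma}\label{lem:sparse}
For each $\rho\geq1$ there is an open $\rho$-sparse set of measure at least $\rho^{-r}/C$.
\end{lemma}

\begin{proof}
We use the greedy argument familiar from Borel colourings~\cite{KST}. By Lemma~\ref{lem:basic}(b), almost every interior point of $Y_0$ is moved by every $\gamma\in\Gamma\setminus\Gamma_0$. Such a point has a sparse neighbourhood, since only finitely many $\gamma$ are involved. Running through a countable cover by such neighbourhoods, we obtain a Borel set $O'$ which is maximal among the sparse sets of these points.

The sets $\gamma O'\cap Y_0$ with $\dist(o,\gamma o)\leq4\rho$ cover almost all the interior of $Y_0$. By Lemma~\ref{lem:basic}(a), their measures add up to at most $C\rho^r$ times the measure of $O'$. Take a compact subset of $O'$ with at least half its measure, and then a small open neighbourhood of this subset.
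\end{proof}

\subsection*{The coboundaries}
Suppose given radii $1\leq\rho_0<\cdots<\rho_L$ with $\rho_{j+1}\geq10\rho_j$. Suppose also that for each $Q\in\cQ$ we have a Lipschitz function $f_Q$ with $|f_Q|\leq1$, supported in a $\rho_{q_0}$-sparse set $O_Q$. Write $\alpha_Q=\alpha_{f_Q}$ and assume that
\begin{equation}\label{eq:tailQ}
\sum_{\gamma\,:\ \dist(\gamma o,\cV(z))>\rho_{q_m}}|\alpha_Q(\gamma^{-1}z)|\leq1/|\cQ|\qquad\text{for all pairs $z$.}
\end{equation}

Fix $Q$. For $\vartheta\in[1,2]$, the thresholds $\vartheta\rho_{q_0}<\rho_{q_1}<\cdots<\rho_{q_{m-1}}$ cut $[0,\infty]$ into $m+1$ intervals, closed on the right. Number them $0,\ldots,m$, pull back $\sgn$, and average over $\vartheta$. The result is an alternating $m$-cocycle $e_Q$ on $[0,\infty]$ with $|e_Q|\leq1$. It is the coboundary of $e'_Q=e_Q(0,\cdot,\ldots,\cdot)$.

We would like to use the cocycle
\begin{equation}\label{eq:naive}
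e_Q\big(\dist(o,g_0o),\ldots,\dist(o,g_mo)\big)\,\alpha_Q(z),
\end{equation}
but the sum of its translates over all boxes need not be uniformly bounded. We therefore modify it when some $g_lo$ is farther than $\rho_{q_m}$ from $o$, by replacing that point with a corner.

Let $\bg$ be a non-empty finite sequence in $G$, of length $i+1$ and with last entry $g$. For a pair $z$, let $\cV(\bg,z)$ be the set of corners of all pairs obtained from $z$ by at most $i$ successive passages to a $g'$-child, each $g'$ being an entry of $\bg$. Put
$$p(\bg,z)=\begin{cases}\dist(o,go)&\text{if this is at most }\rho_{q_m},\\ \dist(o,\cV(\bg,z))&\text{otherwise.}\end{cases}$$
Given sequences $\bg_0,\ldots,\bg_j$ and a bounded Borel function $e$ on $[0,\infty]^{j+1}$, define
$$\hat c[e](\bg_0,\ldots,\bg_j;z)=\sum\pm\,e\big(p(\bg_0,z_0),\ldots,p(\bg_j,z_j)\big)\,\alpha_Q(z_0).$$
The sum is over all chains $z=z_{j+1},z_j,\ldots,z_0$ in which $z_i$ is a child of $z_{i+1}$ with respect to the last entry of $\bg_i$. The sign is the product of the coefficients of these children. The expression is linear in $z\in\cE$, since $z_j$ runs through a basis. If $e$ does not depend on its $i$-th variable, summing over $z_i$ simply removes $\bg_i$, because a composition of changes of basis is a change of basis. Hence $\hat c[de]=d\hat c[e]$.

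Next we subdivide barycentrically:
$$c[e](g_0,\ldots,g_j;z)=\sum_\pi\sgn(\pi)\,\hat c[e](\bg^\pi_0,\ldots,\bg^\pi_j;z).$$
Here $\pi$ runs over the permutations of $\{0,\ldots,j\}$, and $\bg_i^\pi$ is the subsequence of $(g_0,\ldots,g_j)$ indexed by the set $\pi\{0,\ldots,i\}$. Subdivision commutes with $d$. So $c_Q=c[e_Q]$ is the coboundary of $c[e'_Q]$. If all $\dist(o,g_lo)\leq\rho_{q_m}$, then only $\pi=\mathrm{id}$ contributes to $c_Q$, because $e_Q$ is alternating. In that case $c_Q$ equals~\eqref{eq:naive}.

Finally, set
\begin{equation}\label{eq:c}
c(\bg;z)=\sum_{Q\in\cQ}\sum_{\gamma\in\Gamma}c_Q(\gamma^{-1}\bg;\gamma^{-1}z)\,\gamma v .
\end{equation}
By~\eqref{eq:tail} with $t=0$, the same series with $c[e'_Q]$ in place of $c_Q$ is bounded on pairs. Thus $\tilde c$ is a coboundary modulo $\cN(V)$.

\begin{lemma}\label{lem:bounded}
For all $\bg\in G^{m+1}$ and all pairs $z$, we have $\sum_{Q,\gamma}|c_Q(\gamma^{-1}\bg;\gamma^{-1}z)|\leq C$.
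\end{lemma}

\begin{proof}
There is a bounded number of permutations $\pi$ and chains $(z_i)$ for $(\bg,z)$. By equivariance, their translates serve for every $Q$ and $\gamma$. So fix $\pi$ and a chain. Let $\cV^+$ consist of the points $g_lo$ and the points of the sets $\cV(\bg^\pi_i,z_i)$; it has at most $C$ elements.

By~\eqref{eq:tailQ}, the terms with $\dist(\gamma o,\cV(z_0))>\rho_{q_m}$ add up to at most $1$. Consider any other non-zero term. We have $\cV(z_0)\subseteq\cV(\bg^\pi_i,z_i)$ for all $i$. Therefore every argument of $e_Q$ is at most $\rho_{q_m}$, and is the distance from $\gamma o$ to a point of $\cV^+$. Ordering these points $o_0,\ldots,o_m$ by increasing distance, we find
$$\dist(\gamma o,o_0)\leq2\rho_{q_0},\qquad \rho_{q_{l-1}}<\dist(\gamma o,o_l)\leq\rho_{q_l}\quad(1\leq l\leq m).$$
Thanks to the average over $\vartheta$, we also have $|e_Q|\leq\dist(o_0,o_1)/\rho_{q_0}$.

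We may fix $(o_0,\ldots,o_m)$. For each $Q$, the sum of $|\alpha_Q(\gamma^{-1}z_0)|$ over the relevant $\gamma$ is at most $C$, by~\eqref{eq:sparse}. It remains to sum the bound for $|e_Q|$ over $Q$. Put $\rho_{L+1}=10\rho_L$, and let $\mu_l$ be the least $j\geq0$ with $\dist(o_0,o_l)\leq\rho_j$. This does not depend on $Q$. The triangle inequality gives
$$\mu_l\leq q_l+1\quad(l\geq1),\qquad \mu_l\geq q_{l-1}\quad(l\geq2).$$
Let $i=\max(0,q_0-\mu_1)$. Then $|e_Q|\leq10^{-i}$, and the point $(\mu_1+i,\mu_2,\ldots,\mu_m)$ is within sup-distance $1$ of $Q$. As the boxes are disjoint, at most $3^m$ of them occur for each $i\geq0$. The total is at most $3^m\sum_i10^{-i}$.
\end{proof}

\subsection*{The parameters and the test}
Fix $\rho_0\geq1$, independently of $K$, so large that $\Omega o$ lies within $\rho_0/2$ of $o$ and that
\begin{equation}\label{eq:volume}
\int_{\dist(o,xo)\leq\rho/2}\phi(xy_0)\,dx\ \geq\ \frac{\rho^r}{C}\int_Y\phi
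\end{equation}
for all $\rho\geq\rho_0$ and all $\phi\geq0$ supported in $Y_0$. This is possible because $Z$ acts properly and cocompactly on $\fa$. For $j=1,\ldots,L$ we then make the following choices, in this order.
\begin{itemize}
\item[(1)] An integer $T_j\geq10K\rho_{j-1}$, which is a multiple of $T_{j-1}$ if $j>1$. We take $T_1$ large in terms of $K$.
\item[(2)] A small number $\delta_j>0$. For each box with $q_m=j$, take $O_Q$ from Lemma~\ref{lem:sparse} with $\rho=\rho_{q_0}$. Choose finitely many Lipschitz functions $0\leq\psi_{Q,i}\leq1$, with disjoint supports of diameter at most $\delta_j$ contained in $O_Q$, such that $\int_Y\sum_i\psi_{Q,i}^2\geq\rho_{q_0}^{-r}/C$. Put
$$f_Q=\sum_i\epsilon_{Q,i}\,\psi_{Q,i},$$
where all the $\epsilon_{Q,i}$ are independent uniform signs.
\item[(3)] A radius $\rho_j\geq100T_j$, so large that \eqref{eq:tailQ} holds for these boxes and all values of the signs. This is possible by~\eqref{eq:tail}.
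\end{itemize}
Below we impose two conditions on $\delta_j$ and one more on $\rho_j$. Each involves only $K$ and parameters chosen earlier. The cochain $c$ of~\eqref{eq:c} now depends on the signs. We write $\EE_\epsilon$ for the expectation over them.

The test is also random, independently of the signs. Take $\lambda$, and an independent integer $t_0$ uniform in $[0,T_L)$. Let $Q$ be the box of $\lambda$, write $j=q_m$ and $\rho=\rho_{q_0}$, and put
$$t_l=T_{\lambda_l}\big(\lfloor t_0/T_{\lambda_l}\rfloor+2\big)\quad(1\leq l\leq m),\qquad \ba=(a^{t_0},\ldots,a^{t_m}),\qquad z=a^{t_m}z(3T_j).$$
Thus $T_{\lambda_l}<t_l-t_0\leq2T_{\lambda_l}$, and all $t_l$ lie in $[t_m-2T_j,t_m]$. For $T_1$ large, the atoms of every $a^{-t_l}z$ are therefore as close to $y_0$ as we wish. The map $h\mapsto hy_0$ is an $A$-equivariant homeomorphism from $N^-N$ onto a neighbourhood of $y_0$. So we can arrange that
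\begin{equation}\label{eq:atoms}
\text{the atoms of $z$ are points $hy_0$ to which (E1) applies at $\ba$, with $\varepsilon=1/K$.}
\end{equation}
In particular $z$ is generic. We label these $h\in N^-N$ by a chamber of $\sigma_+$ and a chamber of $\sigma_-$. For a fixed label, $h$ depends only on $j$ and $t_m$, and the weight of the atom is constant.

Finally, define $\theta=a^{t_0}\theta_Q\in\lft(G,W^*)^\Gamma\subseteq U^*$, where
$$\theta_Q(x)=\sum_{\gamma\,:\ \dist(\gamma o,xo)\leq\rho/2}f_Q(\gamma^{-1}xy_0)\,\gamma v^* .$$
By~\eqref{eq:sparse}, we have $\|\theta\|_\infty\leq|\Gamma_0|$.

\begin{lemma}\label{lem:lower}
There is $c_0>0$, independent of $K$, such that for every $(\lambda,t_0)$
$$\EE_\epsilon\big\langle\tilde c[\ba;z],\theta\big\rangle\geq c_0-C/K .$$
\end{lemma}

\begin{proof}
Each $c_{Q'}$ is linear in $f_{Q'}$, and $\theta$ is linear in $f_Q$. So only the box $Q$ contributes to the expectation. Translating by $a^{-t_0}$, we may assume $t_0=0$. Then $(\ba,z)$ belongs to a finite set determined by $T_j$.

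Put $\bg=(a^{t_l}k_l)_l$ with $\bk\in\Omega^{m+1}$. For each $\bk$, the definition of $c_Q(\bg;z)$ involves finitely many corners, and these do not depend on $\rho_j$. We require $\rho_j$ to be so large that they all lie within $\rho_j/4$ of $o$, except for a proportion $1/K$ of the $\bk$.

For the non-exceptional $\bk$, and all $x$ and $\gamma$, the term $c_Q(\gamma^{-1}x\bg;\gamma^{-1}xz)$ is given by~\eqref{eq:naive}. This is clear if all $\dist(\gamma o,xg_lo)\leq\rho_j$. Otherwise $\dist(\gamma o,xo)\geq\rho_j/2$. Then all arguments of $e_Q$, in either formula, exceed $2\rho$, and both formulas give zero. For the exceptional $\bk$, both sums over $\gamma$ are bounded by $C$, by Lemma~\ref{lem:bounded} and by~\eqref{eq:sparse} respectively. Hence we may use~\eqref{eq:naive} for all $\bk$, at a cost of $C/K$.

Unfold the integral over $\Gamma\bsl G$. We are left with the average over $\bk$ of
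$$\int_{\dist(o,xo)\leq\rho/2}\ \sum_{\gamma,y,w}\pm\,\nu(w)\,e_Q\big((\dist(\gamma o,xg_lo))_l\big)\,\langle\gamma v,v^*\rangle\ \EE_\epsilon\big[f_Q(xy_0)f_Q(\gamma^{-1}xyw^{-1})\big]\,dx .$$
Here $y$ runs over the atoms of $z$, with weights $\pm$, and $w$ runs over $\cW$. The factor $e_Q$ confines $\gamma$ to a finite set determined by $T_j$.

The expectation in this integral lies in $[0,1]$. It vanishes unless the two arguments of $f_Q$ are within $\delta_j$ of each other. Except when $\gamma\in\Gamma_0$, $y=y_0$ and $w=1$, these arguments differ for almost every $x$. This follows from Lemma~\ref{lem:basic}(b) and from the fact that $z$ has no other atom in $y_0\cW$. We can thus require $\delta_j$ to be so small that all such terms together contribute at most $1/K$.

In the remaining terms, $\dist(o,xg_0o)\leq\rho$. For $l\geq1$, the distance $\dist(o,xg_lo)$ is within $\rho$ of $t_l$, and hence lies in $(2\rho_{q_{l-1}},\rho_{q_l}]$. So $e_Q=1$, and these terms add up to
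$$|\Gamma_0|\int_{\dist(o,xo)\leq\rho/2}\ \sum_i\psi_{Q,i}(xy_0)^2\,dx .$$
By~\eqref{eq:volume} and the choice of the $\psi_{Q,i}$, this is at least some constant $c_0>0$.
\end{proof}

Let $\partial_l\ba$ be $\ba$ with its $l$-th entry omitted. It is determined by the random variable $\cF_l$, where
$$\cF_0=\big(\lambda,\lfloor t_0/T_{\lambda_1}\rfloor\big),\qquad \cF_l=\big(t_0,(\lambda_i)_{i\neq l}\big)\quad(l\geq1).$$

\begin{lemma}\label{lem:upper}
Fix $0\leq l\leq m$ and a label for $h$ in~\eqref{eq:atoms}. Let $\Theta$ be the average of $h^{-1}\theta$ over $(\lambda,t_0)$, conditionally on a given value of $\cF_l$. Then $\EE_\epsilon\|\Theta\|_{U^*}\leq CK^{-\kappa}$.
\end{lemma}

\begin{proof}
The superreflexive space $W^*$ has Rademacher type greater than one~\cite{Pisier}. Consequently, if $\Theta_i$ are independent symmetric random vectors in $W^*$ of norm at most $C$, and if $0\leq p_i\leq C/K$ with $\sum p_i\leq C$, then
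\begin{equation}\label{eq:type}
\Big(\EE\Big\|\sum_ip_i\Theta_i\Big\|^2\Big)^{1/2}\leq CK^{-\kappa}.
\end{equation}
For Hilbert spaces this is just orthogonality, with $\kappa=1/2$.

Let $l\geq1$ and group the terms of $\Theta(x)$ by boxes. Different boxes involve independent signs, and each has conditional probability at most $1/K$ by Lemma~\ref{lem:box}. So \eqref{eq:type} applies at every $x$, and we integrate over $\Gamma\bsl G$.

Let $l=0$. Now $Q$ and $h$ are fixed, and $t_0$ is uniform on an interval of length $T=T_{\lambda_1}\geq10K\rho$. Up to translation by an element of $G$,
$$\Theta(x)=\frac1T\sum_{0\leq t<T}\theta_Q(xa^t)=\sum_\gamma p_\gamma(x)\,f_Q(\gamma^{-1}xy_0)\,\gamma v^* ,$$
where $p_\gamma(x)$ is the proportion of $t$ with $\dist(\gamma o,xa^to)\leq\rho/2$. We have $p_\gamma(x)\leq(\rho+1)/T\leq1/K$. By~\eqref{eq:sparse}, the $p_\gamma(x)$ with $\gamma^{-1}xy_0\in O_Q$ add up to at most $|\Gamma_0|$.

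Only finitely many cosets $\gamma\Gamma_0$ have $p_\gamma(x)\neq0$. By Lemma~\ref{lem:basic}(b), the corresponding points $\gamma^{-1}xy_0$ are distinct for almost every $x$. We require $\delta_j$ to be so small that their mutual distances exceed $\delta_j$, for all $x$ outside a subset of $\Gamma\bsl G$ of measure $1/K$. For such $x$, distinct cosets involve independent signs and \eqref{eq:type} applies. On the remaining set we use $\|\Theta\|_\infty\leq|\Gamma_0|$.
\end{proof}

\subsection*{Conclusion}
Suppose that $\hb^m(G,\cM(E))$ is Hausdorff. Then the $m$-coboundaries form a Banach space, onto which $d$ maps $\lft(G^m\times B^2,E)^G$. By Lemma~\ref{lem:bounded} and the open mapping theorem, there is a constant $C'$, independent of $K$ and of the signs, such that
$$\tilde c=db+c^G\quad\text{modulo }\cN(U),\qquad\|b\|\leq C'.$$
Here $b\in\lft(G^m\times B^2,U)^G$ depends on the signs, and $c^G$ is the $U^G$-component of $\tilde c$.

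Evaluate this identity at $(\ba,z)$, using (E2) and~\eqref{eq:atoms}. The term $c^G[\ba;z]$ is $O(1/K)$, because $G$ acts trivially on $U^G$ and $z$ has total mass zero. We obtain
$$\tilde c[\ba;z]=\sum_{l=0}^m\sum_h\pm\,h\,b[\partial_l\ba;y_0]+O\big((1+C')/K\big).$$
Pair this with $\theta$ and average over $(\lambda,t_0)$, conditioning on $\cF_l$ in the $l$-th summand. That summand is then bounded by $C'$ times the mean of $\|\Theta\|_{U^*}$. Now average over the signs. Lemmas~\ref{lem:lower} and~\ref{lem:upper} yield
$$c_0\leq C(1+C')K^{-\kappa},$$
which is false for large $K$. So $\hb^m(G,\cM(E))$ is not Hausdorff for any $m\geq1$, and Proposition~\ref{prop:shift} completes the proof of Theorem~\ref{thm:main}.

\end{document}
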